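\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{defis}[thm]{Definitions}
\numberwithin{equation}{section}

\newcommand{\bp}{{\mathbb P}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\cf}{{\mathcal F}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\Fr}{{\mathrm{Fr}}}
\newcommand{\ch}{{\mathrm{ch}}}
\newcommand{\ent}{{\mathrm{ent}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Sylvester--Gallai configurations]{Sylvester--Gallai configurations in characteristic $p$\\ -- The exact rate of growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{{\bf Introduction}}

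A finite set of points in a projective space is a {\em Sylvester--Gallai configuration} if the line joining any two of its points contains a third. Its {\em dimension} is the dimension of its span. The classical theorem of Sylvester and Gallai says that over the real numbers such a set is collinear. Over the complex numbers the nine flexes of a smooth plane cubic give an example of dimension two, and in 1966 Serre \cite{Se} asked whether there are examples of higher dimension. Kelly \cite{K} showed that there are none, using an inequality of Hirzebruch \cite{Hi}. Other proofs were found later in \cite{EPS} and \cite{DSW}.

In characteristic $p>0$ the dimension is unbounded, as the finite projective spaces $\bp^d(\bF_p)$ show. What takes the place of Serre's question is the following problem (see \cite[Chapter 5]{D} for the background):

{\em How many points must a Sylvester--Gallai configuration of dimension $d$ over a field of characteristic $p$ have?}

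Write $N_p(d)$ for the least possible number. A doubling argument, valid for all matroids, gives $N_p(d)\ge 2^{d+1}-1$ (Murty \cite{Mu}). This settles the case $p=2$. Estimates of the same kind enter the work of Saxena and Seshadhri \cite{SS} on polynomial identities over arbitrary fields, but they do not see the characteristic. Bhattacharyya, Dvir, Saraf and Shpilka \cite{BDSS} used additive combinatorics to show that a configuration of $n$ points {\em with coordinates in the prime field} satisfies $d\le {\mathrm{poly}}(p)+O(\log_p n)$. In the other direction, the bounds known in characteristic zero persist when $p$ is at least exponentially large in $n$ (see \cite{BDWY}). For incidences in the plane there is now the Szemer\'edi--Trotter theorem of Lewko \cite{Le} over arbitrary fields, which however says nothing directly about configurations whose lines are short.

In this paper we determine the rate of growth of $N_p(d)$. The main result (Theorem~\ref{thm:main}) reads:

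{\em There is an absolute constant $c>0$ such that a Sylvester--Gallai configuration of dimension $d\ge 2$, over any field of characteristic $p$, has at least $c\,p^{\,d-2}$ points.}

The point is that $c$ depends on neither $p$ nor $d$. Simple examples (Proposition~\ref{prop:cones}) give
\[
\begin{aligned}
c\,p^{\,d-2}&\le N_p(d)\le 10\,p^{\,d-2} &&\text{if } p\equiv 1 \bmod 3,\\
c\,p^{\,d-2}&\le N_p(d)\le 4\,p^{\,d-1} &&\text{for all } p.
\end{aligned}
\]
Thus, as a bound valid for all primes, the theorem is best possible in every dimension apart from the value of $c$. In particular $N_p(d)^{1/d}\to p$ for each $p$, and the largest dimension of a configuration with at most $n$ points is $\log_p n+O(1)$, uniformly in $p$. Our value of $c$ is very small, and for $p\not\equiv 1\bmod 3$ we do not locate $N_p(d)$ within the second range.

The proof is by induction on $d$. One places a hyperplane at infinity and cuts the rest of the configuration into parallel slices. To get the base $p$ one needs at least $p$ slices at all but a bounded number of steps, for even $p-1$ slices would lose a factor exponential in $d$. We therefore prove the following statement (Corollary~\ref{cor:pencil}). Beyond a dimension $d_0$ {\em independent of $p$}, every hyperplane spanned by the configuration belongs to a pencil containing at least $p+1$ such hyperplanes. The number $p+1$ is attained in $\bp^d(\bF_p)$. If $d_0$ is allowed to depend on $p$, the existence of some pencil of this size follows from the growth rate theorem of Geelen, Kung and Whittle \cite{GKW}.

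The argument has two halves. The first produces pencils whose size is a small multiple of $p$. To a set of points which is semi-stable in the sense of geometric invariant theory we attach a semi-stable vector bundle on one of Hirzebruch's covers of the plane. Over the complex numbers, parabolic bundles attached to arrangements were used by Panov \cite{P} and by de Borbon and Panov \cite{BP}, and our Theorem~\ref{thm:ineq} is their inequality, for equal weights, with an error term. (See also Kroeker and Lund \cite{KL}.) The error term measures the instability created by Frobenius, which we control by the work of Shepherd-Barron \cite{SB}, Sun \cite{Su} and Langer \cite{La}. The second half passes from a small multiple of $p$ to $p$ itself. We assemble many pencils into a box of linear forms, keeping the affine part of the configuration large by an entropy inequality. If each of these forms took fewer than $p$ values, their $(p-1)$-st powers would force the affine part to be small. The exact threshold comes from the fact that no multinomial coefficient of degree $p-1$ vanishes modulo $p$.

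\subsection{Conventions, Notations and Definitions}
Extending the ground field changes nothing, so $k$ denotes an algebraically closed field of characteristic $p>0$. Vector spaces are finite dimensional over $k$, and $\bp(V)$ is the set of one dimensional subspaces of $V$. For a subspace $W\subset V$ the quotient map is $\pi_W\colon V\to V/W$. A constant is {\em absolute} if it depends on nothing, in particular not on $p$.

\begin{defis} A {\em configuration} in $V$ is a finite set $S\subset\bp(V)$ which spans $V$. Its {\em rank} is $\dim V$ and its {\em dimension} is $\dim V-1$. A {\em flat} of $S$ is a subspace of $V$ spanned by points of $S$. The flats of dimension $2$, of dimension $3$ and of codimension $1$ are the {\em lines}, {\em planes} and {\em hyperplanes} of $S$. We call $S$ an {\em SG configuration} if each of its lines contains at least three points of $S$.
\end{defis}

We also use the following notations.

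1) For a subspace $W$ we put $S_W=S\cap\bp(W)$.

2) For a flat $W$, the image of $S\setminus S_W$ in $\bp(V/W)$ is denoted $S/W$. Its flats are the spaces $W'/W$ with $W'\supset W$ a flat of $S$.

3) For $x\in S$, the number of lines of $S$ through $x$ is $\ell_x=|S/x|$.

4) Throughout,
\[
\gamma=\frac{1}{22400},\qquad t=\max\{3,\lceil\gamma p\rceil\},\qquad \theta=\frac{t+1}{2}.
\]

\section{{\bf The Main strategy}}\label{s:main}

In this section we set up the induction and reduce the theorem to three statements, which are proved in the remaining sections.

\subsection{Preliminaries} Let $S$ be an SG configuration and $W$ a flat. Clearly $S_W$ is an SG configuration in $W$. So is $S/W$ in $V/W$. Indeed, if two points of $S$ have distinct images in $\bp(V/W)$, then $\pi_W$ is injective on the line joining them.

\begin{defi} An {\em affine pair} $(A,D)$ in a vector space $H\neq 0$ consists of a non-empty finite set $A\subset H$ and an SG configuration $D$ in $H$ such that
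\[
|A\cap(a+w)|\ge 2\qquad (a\in A,\ w\in D).
\]
Its {\em dimension} is $\dim H$. Its {\em width} is the maximum of $|\pi_F(A)|$ over the hyperplanes $F$ of $D$.
\end{defi}

Affine pairs arise as follows. Let $S$ be an SG configuration of dimension $d\ge1$ in $V$, and $H$ a hyperplane of $S$. Choose $v\in V\setminus H$ and set
\[
A=\{a\in H\mid \la v+a\ra\in S\},\qquad D=S_H.
\]
Then $A$ is in bijection with $S\setminus S_H$. For $a\in A$ and $w\in D$, a third point of $S$ on the line through $\la v+a\ra$ and $w$ lies outside $H$, and gives a second point of $A\cap(a+w)$. So $(A,D)$ is an affine pair of dimension $d$.

\begin{lem}\label{lem:pair} Let $(A,D)$ be an affine pair in $H$ and $F$ a flat of $D$.
\begin{enumerate}
\item[(i)] $|A\cap(a+F)|\ge 1+|D_F|$ for all $a\in A$.
\item[(ii)] If $F\neq H$, then $(\pi_F(A),D/F)$ is an affine pair, whose width is at most that of $(A,D)$.
\end{enumerate}
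\end{lem}

\proof The sets $a+w$, $w\in D_F$, meet pairwise only in $a$, and each contains another point of $A$. This gives (i). If $w\in D\setminus D_F$, then $\pi_F$ is injective on $a+w$, so the quotient is an affine pair. The inverse image of a hyperplane of $D/F$ is a hyperplane of $D$, whence the assertion on widths. \qed

\begin{cor}\label{cor:half} Let $S$ be an SG configuration of $n$ points. A hyperplane of $S$ contains at most $(n-1)/2$ of them, and a subspace of codimension $j$ contains at most $n/2^j$.
\end{cor}

\proof The first assertion is Lemma~\ref{lem:pair}(i) with $F=H$. For the second, replace the subspace $W$ by the flat spanned by $S_W$, and apply the first assertion along a maximal chain of flats from this flat to $V$. \qed

\subsection{The three estimates}\label{ss:three} We shall prove the following.
\begin{enumerate}
\item\label{one} An SG configuration of dimension $3$ has more than $p/700$ points (Proposition~\ref{prop:kelly}).
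\item\label{two} An affine pair of dimension at least $4$ has width at least $\theta\ge\gamma p/2$ (Corollary~\ref{cor:weak}).
\item\label{three} There is an absolute constant $d_0\ge4$ such that an affine pair of dimension at least $d_0$ has width at least $p$ (Theorem~\ref{thm:width}).
\end{enumerate}

\subsection{The number of points} Granting (\ref{one})--(\ref{three}), we deduce the results stated in the Introduction.

\begin{thm}\label{thm:main} There is an absolute constant $c>0$ such that every SG configuration of dimension $d\ge2$ over $k$ has at least $c\,p^{\,d-2}$ points.
\end{thm}

\proof Let $g(d)$ be the minimum of $|S\setminus S_H|$ over all SG configurations $S$ of dimension $d$ and all hyperplanes $H$ of $S$. By (\ref{one}) and Corollary~\ref{cor:half}, $g(3)>p/1400$.

Let $d\ge4$, and let $(A,D)$ be the affine pair attached to such $S$ and $H$ and to a vector $v\notin H$. Let $F$ be a hyperplane of $D$ and $a\in A$. Then $W=F+\la v+a\ra$ is a flat of $S$, and $S_W$ is an SG configuration of dimension $d-1$ having $F$ as a hyperplane. The points of $S_W\setminus S_F$ correspond to those of $A\cap(a+F)$. Hence each non-empty fibre of $\pi_F$ on $A$ has at least $g(d-1)$ elements. By (\ref{two}) and (\ref{three}),
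\[
g(d)\ge \frac{\gamma p}{2}\,g(d-1)\quad(d\ge4),\qquad\quad g(d)\ge p\,g(d-1)\quad (d\ge d_0).
\]
So $g(d)\ge c\,p^{\,d-2}$ for $d\ge3$, with $c=(\gamma/2)^{d_0}/1400$. The case $d=2$ is trivial since $c<1$. \qed

\begin{cor}\label{cor:pencil} Let $S$ be an SG configuration of dimension at least $d_0$ in $V$. Every hyperplane of $S$ contains a flat of codimension two in $V$ which lies in at least $p+1$ hyperplanes of $S$.
\end{cor}

\proof Keep the notation of the last proof. By (\ref{three}) we can choose $F$ with $|\pi_F(A)|\ge p$. The hyperplanes are $H$ and the $F+\la v+a\ra$, $a\in A$. \qed

\medskip

In the language of matroids, a simple $k$-representable matroid of rank greater than $d_0$ has either a two point line or a minor isomorphic to $U_{2,p+1}$.

\begin{prop}\label{prop:cones} Let $d\ge2$. There is an SG configuration of dimension $d$ over $\bF_p$ with at most $4p^{\,d-1}$ points. If $p\equiv1\bmod 3$, there is one with at most $10p^{\,d-2}$ points.
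\end{prop}

\proof Let $C\subset\bp(\bF_p^3)$ be an SG configuration. Let $S\subset\bp(\bF_p^3\oplus\bF_p^{d-2})$ consist of the points of the vertex $\bp(\bF_p^{d-2})$ and the points which project into $C$. Then $S$ has dimension $d$ and at most $(|C|+1)p^{\,d-2}$ points. Consider a line through two points of $S$. If it meets the vertex, all its $\bF_p$-points lie in $S$. If not, it projects isomorphically onto a line of $C$, and so contains three points of $S$. Thus $S$ is an SG configuration.

For any $p$ we may take for $C$ the $3p+1$ points on three concurrent lines. If $p\equiv1\bmod3$ we may take the nine flexes of $x^3+y^3+z^3=0$. \qed

\section{{\bf Semi-stable configurations}}\label{s:ss}

The aim of this section is to show that a set of points which is small compared to $p$, and is not concentrated on a subspace, spans many lines.

\subsection{The inequality}

\begin{defi} A configuration $S$ of $n$ points and of rank $r$ is {\em semi-stable} if $|S_W|\le (n/r)\dim W$ for every subspace $W$.
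\end{defi}

An SG configuration is semi-stable. This follows from Corollary~\ref{cor:half}, because $r\le (r-j)(j+1)\le(r-j)2^j$ for $0\le j<r$.

\begin{thm}\label{thm:ineq} Let $S$ be a semi-stable configuration of $n$ points and of rank $r\ge3$. Then
\[
\frac1{n^2}\sum_{x\in S}\ell_x\ \ge\ 1-\frac2r-18\,r(r-1)^2\Big(\frac np\Big)^2 .
\]
\end{thm}

The proof is completed in \S\ref{ss:end}. Until then we fix $S=\{\la v_1\ra,\dots,\la v_n\ra\}\subset\bp(V)$ as in the theorem, and write $\ell_i$ for $\ell_{\la v_i\ra}$. The letter $X$ runs over the lines of $S$, and $m_X=|S_X|$. We write $i\in X$ for $v_i\in X$. Put $I=\sum_i\ell_i=\sum_Xm_X$. Counting pairs of points gives
\begin{equation}\label{eq:pairs}
\sum_X m_X^2=n(n-1)+I.
\end{equation}

\subsection{The Kummer cover}\label{ss:kummer} We follow the construction of \cite{Hi}. Choose a linear map from $V$ onto the space of linear forms on $\bp^2$ which is injective on the span of any three of the $v_i$. Let $\lambda_i$ be the image of $v_i$. The $n$ lines $\lambda_i=0$ are distinct, and their points of intersection correspond to the lines $X$ of $S$.

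Let $Z\to\bp^2$ be the blow-up of all these points, including the double points. Denote the exceptional curves by $E_X$ and the proper transforms of the lines by $C_i$. The $C_i$ are pairwise disjoint, and
\[
C_i^2=1-\ell_i,\qquad E_X^2=-1,\qquad C_i\cdot E_X=\begin{cases}1& i\in X,\\ 0& i\notin X.\end{cases}
\]
Fix $N\in\{2n+1,2n+2\}$ prime to $p$. Let $f\colon Y\to Z$ be the normalization of $Z$ in the field generated over $k(Z)$ by $N$-th roots of all the $\lambda_i/\lambda_j$. This is a Galois cover, and we write $\delta$ for its degree. Let $L$ be the pull-back to $Y$ of the class of a line in $\bp^2$. It is nef, and $L^2=\delta$.

\begin{lem}\label{lem:kummer} The surface $Y$ is smooth, and $f^*C_i=NR_i$, $f^*E_X=NR_X$ with $R_i$, $R_X$ reduced divisors. Moreover there is an injection $\Omega_Y\hookrightarrow\co_Y((n-1)L)^{\oplus2}$.
\end{lem}

\proof Let $z\in C_i\cap E_X$. Choose $j\in X$ with $j\neq i$, and $l\notin X$. Then $u=\lambda_j/\lambda_l$ and $u'=\lambda_i/\lambda_j$ are local equations of $E_X$ and $C_i$, and form a regular system of parameters at $z$. We have $\lambda_i/\lambda_l=uu'$, and every other $\lambda_a/\lambda_l$ is a unit or $u$ times a unit. So, over a neighbourhood of $z$, the surface $Y$ is \'etale over the smooth surface obtained by adjoining $u^{1/N}$ and $u'^{1/N}$. At a point lying on just one of the curves $C_i$, $E_X$ the same holds with one parameter, and elsewhere $f$ is \'etale. This proves the first assertion.

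Let $x_0,x_1,x_2$ be coordinates on $\bp^2$. The two sections $\lambda_1\cdots\lambda_n\,\partial/\partial x_0$ and $\lambda_1\cdots\lambda_n\,\partial/\partial x_1$ of $T_{\bp^2}(n-1)$ are generically independent and vanish on all our lines. They therefore lift to $Z$, where they are tangent to the $C_i$ and the $E_X$. By the local description above they lift further to $Y$. Dually we get a map $\Omega_Y\to\co_Y((n-1)L)^{\oplus2}$ which is generically an isomorphism, hence injective. \qed

\subsection{The bundle of a configuration} Put $M_i=\sum_{X\ni i}m_XR_X$. Inside the constant sheaf $V\otimes_k k(Y)$ define
\[
\ce_0=V\otimes\co_Y+\sum_X X\otimes\co_Y(m_XR_X),\qquad
\ce=\ce_0+\sum_i v_i\otimes\co_Y(2R_i+M_i).
\]
This is a parabolic bundle on $Z$ presented on a cover, as in \cite{Bi}, but we shall not need that language. Near a point of $R_i\cap R_X$, a basis of $V$ adapted to the flag $\la v_i\ra\subset X\subset V$ identifies $\ce$ with
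\[
\co_Y(2R_i+m_XR_X)\oplus\co_Y(m_XR_X)\oplus\co_Y^{\,r-2}.
\]
The description at other points is similar. Thus $\ce$ is a vector bundle of rank $r$, and in the Grothendieck group
\[
[\ce]=r[\co_Y]+2\sum_X\big([\co_Y(m_XR_X)]-[\co_Y]\big)+\sum_i\big([\co_Y(2R_i+M_i)]-[\co_Y(M_i)]\big).
\]
Here the two sums are the classes of $\ce_0/(V\otimes\co_Y)$ and of $\ce/\ce_0$.

Slopes are taken with respect to $L$, so that $\mu(\cf)=c_1(\cf)\cdot L/{\mathrm{rk}}\,\cf$. Since $R_i\cdot L=\delta/N$ and $R_X\cdot L=0$,
\begin{equation}\label{eq:slope}
\mu:=\mu(\ce)=\frac{2n\delta}{rN}.
\end{equation}
Intersection numbers among the $R_i$, $R_X$ are $\delta/N^2$ times those among the $C_i$, $E_X$. Using \eqref{eq:pairs} we find
\begin{equation}\label{eq:ch2}
\begin{aligned}
2\,\ch_2(\ce)&=2\sum_Xm_X^2R_X^2+\sum_i\big(4R_i^2+4R_i\cdot M_i\big)\\
&=\frac{\delta}{N^2}\Big(-2\sum_Xm_X^2+4(n-I)+4\sum_Xm_X^2\Big)=\frac{2\delta}{N^2}\,(n^2+n-I).
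\end{aligned}
\end{equation}

\begin{lem}\label{lem:ss} The bundle $\ce$ is slope semi-stable with respect to $L$.
\end{lem}

\proof Let $\cf\subset\ce$ be the maximal destabilizing subsheaf, of rank $s$ say. It is unique, hence invariant under the Galois group of $f$. Its generic fibre therefore comes from a subspace of $V\otimes k(\bp^2)$. Let $\cg\subset V\otimes\co_{\bp^2}$ be the saturated subsheaf with this generic fibre, and write $\det\cg=\co(-b)$. As $\det\cg$ embeds in $\wedge^sV\otimes\co_{\bp^2}$, we have $b\ge0$, and if $b=0$ then $\cg=W\otimes\co_{\bp^2}$ for a subspace $W\subset V$.

Put $\cf_0=\cf\cap(V\otimes\co_Y)$. It agrees with the pull-back of $\cg$ outside the inverse image of a finite subset of $\bp^2$, so $c_1(\cf_0)\cdot L=-b\delta$. The sheaf $\cf/\cf_0$ embeds in $\ce/(V\otimes\co_Y)$. The latter is supported on the $R_i$ and $R_X$, and has length $2$ at each generic point of $R_i$.

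If $b\ge1$, it follows that $c_1(\cf)\cdot L\le\delta(-1+2n/N)<0$. This is impossible, since $\mu(\cf)\ge\mu>0$. So $b=0$ and $\cf_0=W\otimes\co_Y$. If $v_i\notin W$, choose a complement of $\la v_i\ra$ in $V$ containing $W$. The local description of $\ce$ then shows that $\cf=\cf_0$ at the generic points of $R_i$. Consequently
\[
c_1(\cf)\cdot L\le \frac{2\delta}{N}\,|S_W|\le\frac{2\delta}{N}\cdot\frac{sn}{r}=s\mu,
\]
by the semi-stability of $S$. \qed

\subsection{Frobenius pull-backs} Let $\Fr$ be the absolute Frobenius morphism of $Y$. A torsion free sheaf is {\em strongly semi-stable} if its pull-backs by all powers of $\Fr$ are slope semi-stable. We need two results of Langer \cite[Theorems 2.7 and 3.2]{La}.

\begin{thm}\label{thm:langer} Let $Y$ be a smooth projective surface over $k$. Take slopes with respect to a nef divisor which is not numerically trivial, and let $\cg$ be a torsion free sheaf on $Y$.
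\begin{enumerate}
\item[(i)] For some $e\ge0$, all Harder--Narasimhan factors of $(\Fr^e)^*\cg$ are strongly semi-stable.
\item[(ii)] If $\cg$ is strongly semi-stable, then $2\,\ch_2(\cg)\le c_1(\cg)^2/{\mathrm{rk}}\,\cg$.
\end{enumerate}
\end{thm}

The next lemma is the estimate of \cite{SB}, \cite{Su} and \cite[\S2]{La}. We repeat the argument because the bound on $\Omega_Y$ in Lemma~\ref{lem:kummer} is only generically an isomorphism.

\begin{lem}\label{lem:frob} Put $\beta=(r-1)n\delta/(p-1)$. For every $e\ge0$, every Harder--Narasimhan slope $\mu'$ of $(\Fr^e)^*\ce$ satisfies $|\mu'-p^e\mu|\le p^e\beta$.
\end{lem}

\proof Let $\cg$ be semi-stable of rank at most $r$, and let $0=\cg_0\subset\dots\subset\cg_l=\Fr^*\cg$ be the Harder--Narasimhan filtration. For $0<j<l$ the sheaf $\cg_j$ is not preserved by the canonical connection, since otherwise it would descend, by Cartier's theorem, to a destabilizing subsheaf of $\cg$. So there is a non-zero $\co_Y$-linear map $\cg_j\to(\cg_l/\cg_j)\otimes\Omega_Y$. By Lemma~\ref{lem:kummer} there is then a non-zero map $\cg_j\to(\cg_l/\cg_j)((n-1)L)$, whence
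\[
\mu(\cg_j/\cg_{j-1})\le\mu(\cg_{j+1}/\cg_j)+n\delta .
\]
Thus all Harder--Narasimhan slopes of $\Fr^*\cg$ lie within $(r-1)n\delta$ of $p\,\mu(\cg)$.

Now let $\cf$ be any torsion free sheaf of rank $r$. Applying the above to its Harder--Narasimhan factors, and using the flatness of $\Fr$, we get
\[
\mu_{\max}(\Fr^*\cf)\le p\,\mu_{\max}(\cf)+(r-1)n\delta,\qquad
\mu_{\min}(\Fr^*\cf)\ge p\,\mu_{\min}(\cf)-(r-1)n\delta .
\]
By Lemma~\ref{lem:ss} and induction on $e$, $|\mu'-p^e\mu|\le(1+p+\dots+p^{e-1})(r-1)n\delta$. \qed

\subsection{Proof of the inequality}\label{ss:end} Choose $e$ as in Theorem~\ref{thm:langer}(i) for $\ce$. Let the Harder--Narasimhan factors $\cg_j$ of $(\Fr^e)^*\ce$ have ranks $r_j$ and slopes $\mu_j$. By Theorem~\ref{thm:langer}(ii) and the Hodge index theorem,
\[
2\,\ch_2(\cg_j)\le\frac{c_1(\cg_j)^2}{r_j}\le\frac{r_j\mu_j^2}{\delta}.
\]
Since $\sum r_j\mu_j=rp^e\mu$, Lemma~\ref{lem:frob} gives
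\[
\sum_j r_j\mu_j^2=rp^{2e}\mu^2+\sum_jr_j(\mu_j-p^e\mu)^2\le rp^{2e}(\mu^2+\beta^2).
\]
Also $\sum_j\ch_2(\cg_j)=p^{2e}\ch_2(\ce)$. Hence $2\,\ch_2(\ce)\le r(\mu^2+\beta^2)/\delta$. Substituting \eqref{eq:slope} and \eqref{eq:ch2}, we obtain
\[
n^2+n-I\le\frac{2n^2}{r}+\frac{r(r-1)^2n^2}{2}\Big(\frac{N}{p-1}\Big)^2 .
\]
Finally $N\le3n$ and $p-1\ge p/2$, and Theorem~\ref{thm:ineq} follows. \qed

\medskip

We record a consequence of weak Dirac type. Compare \cite{Ha} for the real plane. With other constants it can also be deduced from \cite{Le}.

\begin{cor}\label{cor:dirac} A configuration of rank at least $3$ with $n\le p/51$ points has a point $x$ with $\ell_x\ge n/4$.
\end{cor}

\proof After a general projection, as in \S\ref{ss:kummer}, we may assume that the rank is $3$. If some line contains more than $2n/3$ points, any point off that line will do. Otherwise the configuration is semi-stable, and by Theorem~\ref{thm:ineq} the average of the $\ell_x$ is at least $(1/3-216/51^2)\,n\ge n/4$. \qed

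\section{{\bf Configurations of dimension three}}\label{s:three}

In an SG configuration $\ell_x\le(n-1)/2$, so in rank $4$ Theorem~\ref{thm:ineq} falls just short of a contradiction when $n$ is small. We show that near equality would force almost all planes to have nine points, and that this cannot happen.

\subsection{Planes with nine points} In this subsection $p>3$.

\begin{lem}\label{lem:nine} An SG configuration of rank $3$ has at least nine points. If it has exactly nine, then its points and lines form an affine plane of order $3$.
\end{lem}

\proof Suppose there are $s\le9$ points. A line with $m$ points satisfies $s\ge2m+1$ by Corollary~\ref{cor:half}. Suppose $m\ge4$, so that $m=4$ and $s=9$. Each of the five points off the line is joined to the line by four lines. Each of these contains at least one, hence exactly one, of the other four points off the line. So the lines through a fixed point of our line divide these five points into pairs, which is absurd.

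Thus all lines have three points, and we have a Steiner triple system of order $7$ or $9$. The first is the Fano plane, which is realizable only in characteristic $2$. The second is the affine plane of order $3$. \qed

\medskip

Let $S$ be an SG configuration of any rank. Call $(x,y,z)\in S^3$ {\em good} if $x,y,z$ span a plane containing exactly nine points of $S$. This does not depend on the order of the three points. If the line through $x$ and $y$ has exactly three points, denote the third by $x\circ y$.

Choose a vector representing each point, and denote it by the same letter. When $x\circ y$ is defined, define $\kappa(x,y)\in k^*$ by $x\circ y=\la x+\kappa(x,y)\,y\ra$. Then $\kappa(y,x)=\kappa(x,y)^{-1}$. For a good triple put
\[
\Gamma(x,y,z)=\kappa(x,y)\,\kappa(y,z)\,\kappa(z,x).
\]
This is independent of the chosen vectors. It is unchanged by cyclic permutations and is inverted by transpositions.

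\begin{lem}\label{lem:gamma} {\em (i)} If $(x,y,z)$ is good, then $\Gamma(x,y,z)$ is a primitive cube root of unity.

{\em (ii)} Suppose that any three of $x,y,z,w$ form a good triple, and that $(x\circ y,z,w)$ is good. Then $\Gamma(x,z,w)=\Gamma(y,z,w)$.
\end{lem}

\proof (i) Rescale $y$ and $z$ so that $\kappa(x,y)=\kappa(x,z)=1$. Then $\kappa(y,z)=\Gamma:=\Gamma(x,y,z)$. In the affine plane $\bF_3^2$ one has $a\circ b=-a-b$. Hence
\[
P:=x\circ(y\circ z)=(x\circ y)\circ(x\circ z),\qquad P':=z\circ(x\circ y)=(x\circ z)\circ(y\circ z),
\]
and $y,P,P'$ are collinear. Intersecting the two lines through $P$, and the two through $P'$, gives
\[
P=\la(1+\Gamma)x+y+\Gamma z\ra,\qquad P'=\la x+y+(1+\Gamma)z\ra .
\]
Collinearity with $y$ means $(1+\Gamma)^2=\Gamma$, i.e., $\Gamma^2+\Gamma+1=0$. As $p\neq3$, this proves (i).

(ii) Put $u=x\circ y$, and rescale so that $x+y+u=0$. Then $\kappa$ takes the value $1$ on all pairs from $\{x,y,u\}$. For distinct $a,b\in\{x,y,u\}$ the triple $(a,b,z)$ is good, and $\kappa(b,z)/\kappa(a,z)=\Gamma(a,b,z)$ is a primitive cube root of unity. So $\kappa(x,z)$, $\kappa(y,z)$, $\kappa(u,z)$ are the three cube roots of $\kappa(x,z)^3$, and their product is $\kappa(x,z)^3$. The same holds with $w$ in place of $z$. Therefore
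\[
\Gamma(x,z,w)\,\Gamma(y,z,w)\,\Gamma(u,z,w)=\kappa(x,z)^3\kappa(z,w)^3\kappa(w,x)^3=\Gamma(x,z,w)^3=1 .
\]
Three primitive cube roots of unity whose product is $1$ are equal. \qed

\subsection{Points and pencils}

\begin{prop}\label{prop:kelly} An SG configuration of rank $4$ has more than $p/700$ points.
\end{prop}

\proof Suppose $S$ has rank $4$ and $n\le p/700$ points. Then $p>3$. Put $\eta=648/700^2$. Theorem~\ref{thm:ineq} gives $\sum_x\ell_x\ge(\frac12-\eta)n^2$.

Let $\Phi$ be the number of flags $x\subset X\subset\Pi$ consisting of a point, a line and a plane of $S$. For fixed $x$, the SG configuration $S/x$ has rank $3$ and $\ell_x\le n$ points. By Theorem~\ref{thm:ineq} applied to it, at least $(\frac13-\eta)\ell_x^2$ flags begin with $x$. By the Cauchy--Schwarz inequality,
\[
\Phi\ge\Big(\frac13-\eta\Big)\Big(\frac12-\eta\Big)^2n^3\ge\Big(\frac1{12}-\eta\Big)n^3 .
\]
On the other hand, a non-collinear triple $(x,y,z)$ determines the flag $x\subset x+y\subset x+y+z$. A flag with $|S_X|=m$ and $|S_\Pi|=s$ comes from exactly $(m-1)(s-m)$ triples. By Lemma~\ref{lem:nine} this number is $12$ if $s=9$. Otherwise it is at least $14$, for either $m=3$ and $s\ge10$, or $m\ge4$ and $s-m\ge5$. So if $b$ is the number of elements of $S^3$ which are not good, then
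\[
\Phi\le\frac{n^3-b}{12}+\frac{b}{14}=\frac{n^3}{12}-\frac{b}{84}.
\]
Hence $b\le84\eta n^3$.

We look for $(x_1,x_2,x_3,x_4)\in S^4$ such that any three of the $x_i$ form a good triple, and such that
\[
(x_1\circ x_2,x_3,x_4),\qquad(x_1\circ x_3,x_2,x_4),\qquad(x_2\circ x_3,x_1,x_4)
\]
are good. The first requirement excludes at most $4nb$ quadruples. On the remaining ones the map $(x_1,x_2,x_3,x_4)\mapsto(x_1,x_1\circ x_2,x_3,x_4)$ is defined and injective, so the first displayed triple excludes at most $nb$ more. The same is true of the other two. Since $7nb\le588\eta n^4<n^4$, a suitable quadruple exists.

Write $\Gamma_{ijl}=\Gamma(x_i,x_j,x_l)$. Three applications of Lemma~\ref{lem:gamma}(ii), together with cyclic symmetry, give
\[
\Gamma_{134}=\Gamma_{234}=\Gamma_{342}=\Gamma_{142}=\Gamma_{214}=\Gamma_{314}=\Gamma_{134}^{-1}.
\]
This contradicts Lemma~\ref{lem:gamma}(i). \qed

\begin{prop}\label{prop:long} An SG configuration $S$ of rank $4$ has a line $G$ with $|S/G|\ge t$.
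\end{prop}

\proof For every line $G$ we have $|S/G|\ge3$, as $S/G$ is an SG configuration of rank $2$. So we may assume $\gamma p>3$. Then $q=\lfloor p/700\rfloor$ satisfies $q\ge12$ and $q\ge p/1400$. By Proposition~\ref{prop:kelly}, $S$ contains a non-collinear set of $q$ points. Corollary~\ref{cor:dirac}, applied to this set, gives $x\in S$ with $|S/x|\ge q/4$. Now $S/x$ has rank $3$, so it contains a non-collinear set of $\lceil q/4\rceil$ points. A second application gives a point of $S/x$ lying on at least $q/16\ge\gamma p$ lines of $S/x$. The corresponding line $G$ of $S$ is as required. \qed

\section{{\bf Reduction to the case of a box}}\label{s:box}

We now project an affine pair of large dimension onto one whose hyperplanes include a product family. The difficulty is to keep the image of $A$ large.

\subsection{Entropy of projections} Let $(A,D)$ be an affine pair in $H$, and let ${\mathbf a}$ be a uniformly distributed element of $A$. For a subspace $W\subset H$ let $\ent(W)$ be the Shannon entropy of $\pi_W({\mathbf a})$. Then $\ent(H)=0$ and $\ent(W)\le\log|\pi_W(A)|$. The variable $\pi_{W\cap W'}({\mathbf a})$ is equivalent to the pair $(\pi_W({\mathbf a}),\pi_{W'}({\mathbf a}))$, and $\pi_{W+W'}({\mathbf a})$ is a function of each member of this pair. The submodularity of entropy therefore gives
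\begin{equation}\label{eq:submod}
\ent(W)-\ent(W+W')\ \ge\ \ent(W\cap W')-\ent(W').
\end{equation}

\begin{lem}\label{lem:ent} Let $U$ be a line of $D$ with $|D_U|\ge t$. Then $\ent(w)-\ent(U)\ge\log\theta$ for some $w\in D_U$.
\end{lem}

\proof Fix $t$ points $w$ of $D_U$. The difference $\ent(w)-\ent(U)$ is the conditional entropy of $\pi_w({\mathbf a})$ given $\pi_U({\mathbf a})$. Conditioned on a value of the latter, ${\mathbf a}$ is uniform on a set $B=A\cap(a+U)$, and $|B|\ge t+1$ by Lemma~\ref{lem:pair}(i).

Let $P_w$ be the probability that two independent uniform elements of $B$ have the same image under $\pi_w$. Two distinct elements do so for at most one $w$. So the average of $P_w$ over our $t$ points is at most
\[
\frac1{|B|}+\frac1t\Big(1-\frac1{|B|}\Big)\le\frac2{t+1}=\frac1\theta .
\]
The entropy of the image under $\pi_w$ of the uniform distribution on $B$ is at least $-\log P_w$. By Jensen's inequality its average over $w$ is at least $\log\theta$. Averaging over the fibres $B$, we see that the average of $\ent(w)-\ent(U)$ is at least $\log\theta$. \qed

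\begin{cor}\label{cor:weak} An affine pair of dimension at least $4$ has width at least $\theta$.
\end{cor}

\proof By Lemma~\ref{lem:pair}(ii) we may pass to a quotient of dimension $4$. By Proposition~\ref{prop:long} we may then pass to a quotient of dimension $2$ with $|D|\ge t$. Now apply Lemma~\ref{lem:ent} with $U=H$. \qed

\subsection{Gluing pencils} For $s=(s_1,\dots,s_m)\in k^m$ let $\xi_s$ be the linear form
\[
\xi_s=x_0+s_1x_1+\dots+s_mx_m
\]
on $k^{m+1}$.

\begin{prop}\label{prop:box} Let $m\ge1$, and let $(A,D)$ be an affine pair of dimension at least $8m+4$ and of width $\omega$. Then there are a finite set $B\subset k^{m+1}$ and sets $T_1,\dots,T_m\subset k$, each with $t-1$ elements, such that
\begin{enumerate}
\item[(i)] $|B|\ge\theta^{\,m+1}$;
\item[(ii)] $|\xi_s(B)|\le\omega$ for all $s\in T_1\times\dots\times T_m$.
\end{enumerate}
\end{prop}

\proof By Lemma~\ref{lem:pair}(ii) we are free to replace $(A,D)$ by its quotient by a flat. First reduce to dimension $4(2m+1)$. Dividing a basis of $H$ taken from $D$ into groups of four, write $H$ as a direct sum of $2m+1$ flats of dimension $4$. In each of them choose a line as in Proposition~\ref{prop:long}, and divide by the sum of these lines. We may thus assume that
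\[
H=U_0\oplus\dots\oplus U_m\oplus U_1'\oplus\dots\oplus U_m',
\]
where each summand is a line of $D$ containing at least $t$ points of $D$. Entropies below refer to the uniform distribution on this new set $A$.

For $0\le i\le m$, use Lemma~\ref{lem:ent} to choose $w_i\in D_{U_i}$ with
\[
\ent(w_i)-\ent(U_i)\ge\log\theta,
\]
and let $\la u_i\ra$ be another point of $D_{U_i}$. For $1\le i\le m$ choose two distinct points $y_i,z_i$ of $D$ in $U_i'$. As $D$ is an SG configuration, it contains a third point $y_i'$ on the line through $y_i$ and $\la u_0\ra$, and a third point $z_i'$ on the line through $z_i$ and $\la u_i\ra$. Let $K$ be the flat spanned by all the $w_i$, $y_i'$ and $z_i'$.

The space $H$ is the direct sum of the $\la u_i\ra$, $w_i$, $y_i$, $z_i$, and hence also of the $\la u_i\ra$, $w_i$, $y_i'$, $z_i'$. So the images $\bar u_0,\dots,\bar u_m$ form a basis of $H/K$. We use it to identify $H/K$ with $k^{m+1}$, and put $B=\pi_K(A)$.

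For $0\le i\le m+1$ let $K_i=K+\sum_{j<i}U_j$. Then $K_0=K$ and $K_{m+1}=H$, and $K_i\cap U_i=w_i$ for $i\le m$. By \eqref{eq:submod},
\[
\log|B|\ge\ent(K)=\sum_{i=0}^m\big(\ent(K_i)-\ent(K_i+U_i)\big)\ge\sum_{i=0}^m\big(\ent(w_i)-\ent(U_i)\big).
\]
The last sum is at least $(m+1)\log\theta$, which gives (i).

By the choice of $y_i'$ and $z_i'$, the map $\pi_K$ sends $y_i$ onto $\la\bar u_0\ra$ and $z_i$ onto $\la\bar u_i\ra$. It therefore maps $U_i'$ isomorphically onto $\la\bar u_0,\bar u_i\ra$, and this line contains at least $t$ points of $D/K$. So there is a set $T_i$ of $t-1$ scalars $s_i$ with $\la\bar u_i-s_i\bar u_0\ra\in D/K$. For $s\in T_1\times\dots\times T_m$ the vectors $\bar u_i-s_i\bar u_0$ span the kernel of $\xi_s$. This kernel is thus a hyperplane of $D/K$, and (ii) follows. \qed

\section{{\bf Projections with $p$ values}}\label{s:conclusion}

We have established (\ref{one}) and (\ref{two}) of \S\ref{ss:three}. To prove (\ref{three}) we bound from above the set $B$ of Proposition~\ref{prop:box} when $\omega<p$.

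\subsection{Standard monomials} Fix a monomial order on a polynomial ring, and let $J$ be the ideal of a finite set of points $B$. Call a monomial {\em standard} if it is not the leading monomial of an element of $J$. The standard monomials form a basis of the quotient by $J$, so there are exactly $|B|$ of them \cite[Chapter 5, \S3]{CLO}.

\begin{lem}\label{lem:monomials} Let $\tau\ge1$, let $T_1,\dots,T_m\subset k$ have $\tau+1$ elements each, and let $B\subset k^{m+1}$ be finite. Suppose that $|\xi_s(B)|\le p-1$ for all $s\in T=T_1\times\dots\times T_m$. Then $|B|$ is at most the number of $(a_0,\dots,a_m)\in\{0,\dots,p-1\}^{m+1}$ with
\begin{equation}\label{eq:exponents}
a_0+\sum_{i=1}^m\min\{a_i,\tau\}\le p-2 .
\end{equation}
\end{lem}

\proof Use the graded lexicographic order with $x_0>x_1>\dots>x_m$, and let $J$ be the ideal of $B$. For each $s\in T$ it contains a monic polynomial $P_s$ of degree $p-1$ in $\xi_s$.

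The part of top degree of $\xi_sP_s$ is $\xi_s^p=x_0^p+\sum s_i^px_i^p$. Subtracting two such polynomials, for values of $s$ which differ only in the $i$-th place, we get an element of $J$ with leading monomial $x_i^p$, for $1\le i\le m$.

The part of top degree of $P_s$ is
\[
\xi_s^{\,p-1}=\sum_{a_0+\dots+a_m=p-1}\frac{(p-1)!}{a_0!\cdots a_m!}\;s_1^{a_1}\cdots s_m^{a_m}\;x_0^{a_0}\cdots x_m^{a_m},
\]
and {\em all the multinomial coefficients here are non-zero in $k$}. Let $b_0,\dots,b_m$ be non-negative integers with sum $p-1$ and with $b_i\le\tau$ for $i\ge1$. The divided difference at $b_i+1$ points of $T_i$ is a linear combination of evaluations which sends $s_i^{a}$ to $0$ for $a<b_i$, and $s_i^{b_i}$ to $1$. Apply these functionals, for $i=1,\dots,m$, to the function $s\mapsto P_s$. We get an element of $J$ of degree $p-1$ in which $x_0^{b_0}\cdots x_m^{b_m}$ has a non-zero coefficient. Any other monomial of degree $p-1$ occurring in it has $a_i\ge b_i$ for all $i\ge1$, hence $a_0<b_0$. So $x_0^{b_0}\cdots x_m^{b_m}$ is its leading monomial.

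If $(a_0,\dots,a_m)$ violates \eqref{eq:exponents}, then $x_0^{a_0}\cdots x_m^{a_m}$ is divisible by one of these leading monomials. So the exponents of a standard monomial satisfy \eqref{eq:exponents}, and they are all less than $p$. \qed

\subsection{The width of an affine pair}

\begin{thm}\label{thm:width} There is an absolute constant $d_0$ such that every affine pair of dimension at least $d_0$ has width at least $p$.
\end{thm}

\proof Put $Q=3/\gamma=67200$. Fix an integer $m\ge Q$ so large that
\begin{equation}\label{eq:m}
(Q+1)(mQ)^Q\exp(8/\gamma)<(4/3)^{m+1},
\end{equation}
and let $d_0=8m+4$. These numbers do not depend on $p$.

Suppose an affine pair of dimension at least $d_0$ has width at most $p-1$. Proposition~\ref{prop:box} gives a set $B$ with $|B|\ge\theta^{\,m+1}$, to which Lemma~\ref{lem:monomials} applies with $\tau=t-2$. Note that $\tau\ge t/3\ge\gamma p/3$. We count the solutions of \eqref{eq:exponents}.

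Put $\rho=3\theta/4$. Since $\theta\ge\max\{2,\gamma p/2\}$, we have
\[
\rho-1\ge\theta/4\ge\gamma p/8,\qquad p/\rho\le Q .
\]
Let $z=1-1/\rho\in(0,1)$. For any $M$, the number of $M$-tuples of non-negative integers with sum at most $p$ is at most
\[
z^{-p}\Big(\sum_{a\ge0}z^a\Big)^M=\Big(1+\frac1{\rho-1}\Big)^p\rho^M\le\exp(8/\gamma)\,\rho^M .
\]
In a solution of \eqref{eq:exponents}, let $j$ be the number of indices $i\ge1$ with $a_i\ge\tau$. Then $j\le p/\tau\le Q$. There are at most $m^j$ choices for these indices and at most $p^j$ for the corresponding entries. The other $m+1-j$ entries have sum at most $p$. Therefore, by \eqref{eq:m},
\[
|B|\le\sum_{j=0}^Q m^jp^j\exp(8/\gamma)\,\rho^{\,m+1-j}\le(Q+1)(mQ)^Q\exp(8/\gamma)\,\rho^{\,m+1}<\theta^{\,m+1}.
\]
This contradiction proves the theorem. \qed

\medskip

This gives (\ref{three}) of \S\ref{ss:three}, and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:pencil} are complete.

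\end{document}
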